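\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\sn}{\mathsf n}
\newcommand{\tb}{\bar t}
\newcommand{\gb}{\beta}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\Var}{\operatorname{var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sbi}[1]{[\![#1]\!]}

\begin{document}
\title[Marginal disorder and the diluted Dyson ferromagnet]{Marginal disorder and critical behavior\\ of the diluted Dyson ferromagnet}
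\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For pinning models, marginal disorder is known to move the critical point. The Harris criterion concerns a stronger effect, a change of the critical singularity, and it was formulated for diluted ferromagnets. For the Ising model the marginal dimension is four. There, and just below, Khmelnitskii and Aharony predicted fifty years ago a new and unusual critical behavior. We prove these predictions, to leading order, for the site-diluted spread-out Ising model with Dyson's hierarchical interaction, for arbitrarily weak dilution. In dimension four the susceptibility at distance $\tau$ from the critical point is $\tau^{-1}\exp((\mathtt c+o(1))\sqrt{\log(1/\tau)})$, with an explicit $\mathtt c$ that does not depend on the dilution. The critical specific heat, which diverges in the pure model, is bounded. In dimension $d$ slightly below four, the susceptibility exponent exceeds $1$ by an amount of order $\sqrt{4-d}$ instead of $4-d$, and the critical susceptibility is not self-averaging. The proof is a two-loop renormalization analysis of the law of a random potential. Rare, locally ordered regions are controlled by a subadditive quantity and by the Lee--Yang theorem.
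\\[2mm]
\textit{Mathematics Subject Classification: 82B44, 82B28, 82B27, 60K37}
\\[2mm]
\textit{Keywords: Diluted Ising Model, Harris Criterion, Marginal Disorder, Hierarchical Model, Renormalization Group}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Marginal disorder and critical behavior}
Harris \cite{H} argued that a small density of quenched impurities changes the critical behavior of a ferromagnet when the specific heat exponent of the pure system is positive, and leaves it alone when this exponent is negative. The case of a vanishing exponent, called marginal, has to be decided model by model.

For pinning models the decision was reached by Giacomin, Lacoin and Toninelli \cite{GLT1,GLT2} and completed by Berger and Lacoin \cite{BL}: marginal disorder separates the quenched critical point from the annealed one. This shows that disorder matters, but it does not say what the new critical behavior is. We take up that question for the diluted Ising ferromagnet, the system that Harris had in mind, with Dyson's hierarchical interaction. We do three things.
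\begin{enumerate}
\item At the marginal dimension $d=4$ we identify the singularity of the susceptibility. It differs from the pure one however weak the dilution is.
\item We show that dilution removes the divergence of the specific heat.
\item Just below four dimensions we find the new exponent to leading order, together with the size of the sample-to-sample fluctuations.
\end{enumerate}

\subsection{The model and some basic facts}
Fix integers $b\ge2$ and $R\geq1$, a real number $d\in(2,4]$, and $p\in(0,1]$. Let $\Lambda_N=\{1,\dots,R\}\times\{1,\dots,b\}^N$. A \emph{$k$-block} is a set of $Rb^k$ sites obtained by fixing the last $N-k$ coordinates. The disorder $(\go_x)$ is an IID Bernoulli$(p)$ family with law $\bbP$. For spins $\sigma_x=\pm1$ we put $S_\Lambda=\sum_{x\in\Lambda}\go_x\sigma_x$ and
\begin{equation}
Z_{N,\go}=2^{-|\Lambda_N|}\sum_\sigma\exp\Big(\frac\gb2\sum_{k=0}^{N-1}J_k\sum_{k\text{-blocks }\Lambda}S_\Lambda^2\Big),\qquad J_k=R^{-1}b^{-k(1+2/d)}.
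\end{equation}
The corresponding Gibbs average is $\la\cdot\ra$. For $R=p=1$ and $b=2$ this is Dyson's model \cite{D}. The exponent in $J_k$ makes the model imitate a short-range system in dimension $d$, and $R$ is a spread-out parameter. The pure model is $p=1$.

The susceptibility and the specific heat are
\begin{equation}
\chi_{N,\go}=\frac{\la S_{\Lambda_N}^2\ra}{|\Lambda_N|},\qquad
\chi(\gb)=\lim_{N\to\infty}\bbE\chi_{N,\go},\qquad
\mathcal C_N(\gb)=\frac{\gb^2}{|\Lambda_N|}\,\partial_\gb^2\,\bbE\log Z_{N,\go}.
\end{equation}
By the Griffiths inequalities $\bbE\chi_{N,\go}$ is non-decreasing in $N$ and in $\gb$. We set $\gb_c=\sup\{\gb:\chi(\gb)<\infty\}$ and $\tau=\gb_c-\gb$.

\subsection{The Harris criterion and the predictions}
On $\bbZ^4$ the pure specific heat is expected to diverge like $|\log\tau|^{1/3}$, so dilution is marginal. The field-theoretic analysis \cite{HL,K,GL} follows two small couplings, the quartic interaction $u$ and the variance $v$ of the local temperature. To lowest order they evolve according to
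\begin{equation}\label{eq:oneloop}
\dot u=-\tfrac32\,u\,(u-4v),\qquad \dot v=-v\,(u-4v).
\end{equation}
Both velocities vanish on the line $u=4v$. The motion along this line is therefore governed by cubic (two-loop) terms.

Khmelnitskii \cite{K} deduced that for $d<4$ the exponents expand in powers of $\sqrt{4-d}$. For $d=4$, Aharony \cite{A} and Shalaev \cite{S} predicted a bounded specific heat and
\begin{equation}\label{eq:AS}
\chi\approx\tau^{-1}\exp\Big(\sqrt{\tfrac6{53}|\log\tau|}\Big),
\end{equation}
up to a power of $|\log\tau|$. See \cite{B+,GKR} for numerical tests. Aharony and Harris \cite{AH} predicted that relevant disorder destroys self-averaging at the critical point.

\subsection{Review of the rigorous results}
General theorems constrain a disordered transition without identifying it. Examples are the correlation length bound of \cite{CCFS}, the rounding theorem of \cite{AW} and the smoothing inequality of \cite{GT}. At marginality much is known when the disorder strength is sent to zero with the scale. This includes pinning models and directed polymers \cite{CSZ}, and the four-dimensional Gaussian model with a random mass \cite{GR,DS}. Quenched SLE$_3$ convergence has been announced for the weakly disordered planar Ising model \cite{OAI}, which is a marginal case where disorder is irrelevant.

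The pure hierarchical model near $d=4$ is classical \cite{BS,CE,GK,BBS}. The use of Lee--Yang inequalities to close its recursion on finitely many cumulants is due to Hara, Hattori and Watanabe \cite{HHW}. We do not know of any proof of \eqref{eq:AS} or of the $\sqrt{4-d}$ law in any model, hierarchical or not.

\subsection{The main results}
Fix $b\geq 2$. There are $R_0$ and $d_0<4$, depending only on $b$, such that the three theorems below hold whenever
\begin{equation}\label{eq:ass}
d_0\le d\le4,\qquad p\in(0,1],\qquad pR\ge R_0 .
\end{equation}
In particular $R$ can be kept fixed while $p$ is taken arbitrarily close to $1$. Put
\begin{equation}
\mathtt c_b=\frac23\sqrt{\frac{b-1}{(b+4\sqrt b+1)\log b}}\,.
\end{equation}

\begin{theorem}\label{th:chi}
We have $0<\gb_c<\infty$.
\begin{enumerate}
\item Let $d=4$. If $p<1$ then, as $\tau\searrow0$,
\[
\chi(\gb_c-\tau)=\tau^{-1}\exp\Big((\mathtt c_b+o(1))\sqrt{\log(1/\tau)}\Big).
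\]
If $p=1$ then $\chi(\gb_c-\tau)=\tau^{-1}(\log(1/\tau))^{O(1)}$.
\item Let $d<4$. Every limit point $\gamma$ of $\log\chi(\gb_c-\tau)/\log(1/\tau)$ as $\tau\searrow0$ satisfies
\[
\gamma=\begin{cases}1+\frac12\mathtt c_b\sqrt{4-d}+O\big((4-d)^{7/12}\big)&\text{if }p<1,\\[1mm] 1+\frac16(4-d)+O\big((4-d)^{7/6}\big)&\text{if }p=1,\end{cases}
\]
where the constants in $O(\cdot)$ depend only on $b$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:C}
If $p<1$ then $\sup_N\mathcal C_N(\gb_c)<\infty$. If $p=1$ then $\mathcal C_N(\gb_c)$ diverges, like $N^{1/3+o(1)}$ for $d=4$ and exponentially fast for $d<4$.
\end{theorem}

The third result is about the following two quantities, evaluated at $\gb_c$:
\[
V_N=\frac{\Var\chi_{N,\go}}{(\bbE\chi_{N,\go})^2},\qquad G_N=\frac{\bbE\big[3\la S_{\Lambda_N}^2\ra^2-\la S_{\Lambda_N}^4\ra\big]}{(\bbE\la S_{\Lambda_N}^2\ra)^2}.
\]

\begin{theorem}\label{th:self}
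Let $p<1$ and $\mathtt a_b=(b-1)(b+4\sqrt b+1)$. If $d=4$ then $V_N\sim(18\,\mathtt a_bN)^{-1/2}$ and $G_N\sim4V_N$, while $G_N\sim2/(3(b-1)N)$ in the pure model. If $d<4$, every limit point of $V_N$ equals
\[
\tfrac16\sqrt{(4-d)\log b/\mathtt a_b}\;\big(1+O((4-d)^{1/4})\big).
\]
\end{theorem}

\begin{rem}\rm
The results are for the hierarchical interaction with $pR$ large, and we prove nothing on $\bbZ^4$. The constant $\mathtt c_b$ depends on $b$, as is usual for hierarchical models. Its formal limit as $b\searrow1$ is $\sqrt{2/27}$, to be compared with $\sqrt{6/53}$ in \eqref{eq:AS}. We do not identify the power of the logarithm in \eqref{eq:AS}. For $d<4$ we do not prove that the limit points in Theorems~\ref{th:chi} and~\ref{th:self} are unique.
\end{rem}

Section~\ref{sec:red} derives Theorems~\ref{th:chi} and~\ref{th:self} from one lemma and three propositions. These are proved in Sections~\ref{sec:one}--\ref{sec:high}. Section~\ref{sec:C} treats the specific heat.

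\section{Renormalization, effective couplings and shooting arguments}\label{sec:red}

The predictions come from a formal expansion, and two things stand between that expansion and a proof.
\begin{enumerate}
\item At every scale some blocks are locally ordered, and no expansion applies to them. We measure the damage by a quantity $m$ that is subadditive under renormalization whatever the block looks like. An ordered block is then diluted away by its typical neighbors.
\item The usual derivation sends a number of replicas to zero. We keep this bookkeeping \cite{GL}, but only as a polynomial identity between finitely many moments, with an error term.
\end{enumerate}

\subsection{The recursion}
Set $\nu=pR$ and
\begin{equation}
\begin{gathered}
t=b^{2/d-1},\quad\gl=\sqrt t,\quad\tb=1-t,\quad s=\frac{bt-1}{\tb},\\
\gep=\log(bt^2)=\frac{4-d}{d}\log b,\quad A=1+4t+t^2,\quad B=1-t^2 .
\end{gathered}
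\end{equation}
Let $\xi$ be a standard Gaussian variable with law $\Gamma$, and let $\cP F(x)=\mathbf E F(\gl x+\sqrt{\tb}\,\xi)$.

For an $n$-block $\Lambda$, let $\la\cdot\ra_\Lambda$ be the Gibbs average in $\Lambda$ with the couplings $J_0,\dots,J_{n-1}$, and define
\[
\Phi_\Lambda=(\gb\, bt J_n/\tb\,)^{1/2}S_\Lambda,\qquad U_\Lambda(x)=\tfrac s2x^2-\log\la e^{x\Phi_\Lambda}\ra_\Lambda .
\]
A Gaussian integration gives
\begin{equation}\label{eq:HS}
\cP e^{-U_\Lambda}(x)=(bt)^{-1/2}e^{-sx^2/(2b)}\Big\la\exp\Big(\frac{\tb\,\Phi_\Lambda^2}{2bt}+\frac{x\,\Phi_\Lambda}{b\gl}\Big)\Big\ra_\Lambda .
\end{equation}
The first term in the exponent is the coupling $\gb J_nS_\Lambda^2/2$. The second carries the normalization of level $n+1$. Hence, if $U_n$ denotes the potential of an $n$-block and $U_n^{(i)}$ are independent copies of it,
\begin{equation}\label{eq:RG}
U_{n+1}=\sum_{i=1}^bTU_n^{(i)},\qquad TU(x):=-\log\frac{\cP e^{-U}(x)}{\cP e^{-U}(0)} .
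\end{equation}
The initial condition is $U_0(x)=sx^2/2-\cN\log\cosh(\phi x)$, where $\phi^2=\gb bt/(\tb R)$ and $\cN$ is Binomial$(R,p)$.

We write $a_{2k}(U)=U^{(2k)}(0)$, $r=a_2$ and $a=a_4$. With this notation
\begin{equation}\label{eq:obs}
\chi_{N,\go}=\frac{\tb\,(bt)^{N-1}}{\gb}\,(s-r(U_N)),\qquad
V_N=\frac{\Var r(U_N)}{(s-\bbE r(U_N))^2},\qquad G_N=\frac{\bbE a(U_N)}{(s-\bbE r(U_N))^2}.
\end{equation}

\begin{rem}\rm
Unless stated otherwise, the constants $C,c>0$ and $\vartheta\in(0,1)$ may change from line to line and depend only on $b$. The thresholds $R_0$ and $d_0$ are chosen last, so that $1/\nu$ and $\gep$ are as small as we need. A superscript $+$ refers to the next level.
\end{rem}

\subsection{The size of a potential}
Call $U$ \emph{admissible} if $U(x)=s'x^2/2-\log\la e^{x\Phi}\ra$, where $0\le s'\le s$ and $\Phi$ is a non-negative combination of the spins of a finite Ising ferromagnet in zero field. If $s'=s$ we call $U$ a \emph{block potential}. In that case, by \eqref{eq:HS}, $TU$ is admissible with $s'=s/b$.

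By the Lee--Yang theorem and Hadamard's factorization (see \cite{N}), $\la e^{x\Phi}\ra=\prod_j(1+\zeta_jx^2)$ with $\zeta_j\ge0$. Thus
\begin{equation}\label{eq:LY}
U(x)=\frac r2x^2+\sum_j\big(\zeta_jx^2-\log(1+\zeta_jx^2)\big),\qquad a_{2k}=(-1)^k\frac{(2k)!}{k}\sum_j\zeta_j^k\quad(k\ge2).
\end{equation}
It follows that $r\le U''(x)\le r+ax^2/2$ and $|a_{10}|\le Ca_8^{5/4}$. Moreover, for all real $x$, the remainder of any Taylor polynomial of $U$ of degree at least $2$ is bounded by the first omitted term.

Let $f_U=e^{-U}/\Gamma(e^{-U})$ and define
\begin{gather*}
m(U)=\sup_{x\ge0}(-U'(x)),\qquad \ell(U)=\min\big(\|f_U-1\|_{L^2(\Gamma)},\ell_0\big),\\
\sn(U)=\max\big(|r|,\,a^{1/2},\,(\delta_1|a_6|)^{1/4},\,(\delta_1^2a_8)^{1/6}\big),\qquad X=\sn+K_1\ell+K_2m^2 .
\end{gather*}
Here $\ell_0$ is the supremum of $\|f_U-1\|_{L^2(\Gamma)}$ over admissible $U$ with $m\le1$. It is finite because $-m|x|\le U(x)\le sx^2/2$.

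Give $r,a,a_6,a_8$ the \emph{weights} $1,2,4,6$. Expand $a_{2k}(TU)$ formally in these four variables, and let $F_{2k}$ be the polynomial formed by the terms of weight at most $6$.

\begin{lemma}\label{lem:one}
One can choose $\delta_1>0$, $K_1,K_2\geq1$ and $\theta<1$ so that the following holds for all block potentials $U,U_1,\dots,U_b$, with $U^+=\sum_iTU_i$.
\begin{enumerate}
\item[(i)] $m(U^+)\le\gl\sum_im(U_i)$ and $X(U^+)\le\theta X(U_1)+C\sum_{i\ge2}X(U_i)$.
\item[(ii)] $|r|\le C(1+m^2)$ and $X\le C(\sn+m^2)$. If $a>0$ and $|r\,a_6|\le a^2$, then $m^2\le12|r|^3/a$.
\item[(iii)] $a_{2k}(TU)=F_{2k}(r,a,a_6,a_8)+O(X^7)$ for $k\le4$. In particular
\[
r(TU)=t\,(r-\tb r^2+\tb a/2)+O(X^3),\qquad a(TU)=t^2a+O(X^3).
\]
\end{enumerate}
\end{lemma}

\subsection{The effective couplings}
Let $q_j=\sum_{\alpha=1}^L\varphi_\alpha^j$ be the power sums of $L$ variables. Polynomials in $q_0=L,q_2,q_4,\dots$ are preserved by the Laplacian $\Delta$, by $\cP^{\otimes L}$, and by contraction of derivatives in $\varphi$. The resulting formulas are polynomial in $q_0$, and \emph{we set $q_0=0$ in them}. Degree always means degree in $\varphi$.

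Give $q_{2k}$ the weight of $a_{2k}$. Let $\cU_n$ be the part of weight at most $6$ of the formal series
\[
-\log\bbE\exp\Big(-\sum_{k=1}^4a_{2k}(U_n)\,\frac{q_{2k}}{(2k)!}\Big).
\]
Its coefficients are, up to numerical factors, finitely many joint cumulants of the $a_{2k}(U_n)$. With $:\!F\!:\,=e^{-\Delta/2}F$, decompose by degree:
\begin{equation}\label{eq:coupl}
\cU_n=\;:\!Q_2+Q+Q_6+Q_{\ge8}\!:\,,\qquad Q_2=\frac{\mu_n}2q_2,\qquad Q=\frac{u_n}{24}q_4-\frac{v_n}8q_2^2 .
\end{equation}
This defines $\mu_n,u_n,v_n$, which are continuous in $\gb$. We also put
\begin{gather*}
h_n=\sqrt{u_n},\qquad\vr_n=4v_n/u_n,\qquad\bar u_n=u_n\vr_n^3,\qquad n(\gb)=\inf\{n:|\mu_n|>u_n^{3/4}\},\\
I=\{\gb:|s-\nu\phi^2|\le2(2s^2/\nu)^{3/4}\}.
\end{gather*}
Note that $\bar u$ is conserved by \eqref{eq:oneloop}. Below, $\Theta\geq\max(3,2/(1-\gl))$ is a fixed constant and $k$ is a large exponent. Both depend only on $b$, and $k$ is chosen to meet the requirements of Sections~\ref{sec:two}--\ref{sec:high}.

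\begin{proposition}\label{pr:flow}
Let $\gb\in I$ and let $n\le n(\gb)$ be finite. Then
\begin{gather}
0<u_n\le C\big((\nu^2+n)^{-1/2}+\sqrt\gep\big),\qquad-1\le\vr_n\le3,\qquad|\mu_n|\le Cu_n^{3/4},\label{eq:dom}\\
\|X(U_n)\|_{L^k(\bbP)}\le Ch_n,\qquad\bbE e^{\Theta m(U_n)}\le2,\label{eq:mom}
\end{gather}
and, up to errors $O(u_n^2)$,
\begin{equation}\label{eq:ident}
\bbE r(U_n)=\mu_n+v_n-u_n/2,\qquad\Var r(U_n)=v_n,\qquad\bbE a(U_n)=u_n .
\end{equation}
Set $e_j=\vartheta^ju_j+\vartheta^{n-j}u_j^{3/4}$. For $j<n$ we have $|\mu_j|\le C(u_j^2+e_j)$, $\mu_{j+1}=bt\mu_j+O(u_j^{3/2})$, and
\begin{align}
\log(u_{j+1}/u_j)&=\gep-\tfrac32Bu_j(1-\vr_j)+O(u_j^2+e_j),\label{eq:u}\\
\vr_{j+1}-\vr_j&=\tfrac12Bu_j\vr_j(1-\vr_j)+O(u_j^2+e_j).\label{eq:rho}
\end{align}
If moreover $\vr_j\ge1/4$, then
\begin{equation}\label{eq:ubar}
\log(\bar u_{j+1}/\bar u_j)=\gep-\tfrac9{16}ABu_j^2+O\big(u_j^2|1-\vr_j|+u_j^{5/2}+\gep u_j^2+e_j\big).
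\end{equation}
Finally, at the two endpoints of $I$ we have $n(\gb)=0$, with opposite signs of $\mu_0$.
\end{proposition}

The next statement describes the response to a change of temperature. Let $g_n=\Gamma(U_n'')$. Since $r\le g_n\le r+a/2$, we have $\bbE g_n=\mu_n+O(u_n)$ and $\Var g_n\le Cu_n$.

\begin{proposition}\label{pr:resp}
The quantity $D_n=-\partial_\gb\bbE g_n$ is non-negative for every $\gb>0$. For $\gb\in I$ and finite $n\le n(\gb)$,
\begin{equation}\label{eq:D}
\log D_n=n\log(bt)-B\sum_{j<n}\Big(\frac{u_j}2-v_j\Big)+O\Big(\sum_{j<n}(u_j^{7/6}+\gep u_j)\Big)+O_{p,R}(1).
\end{equation}
If $p<1$, then $\frac12\log(b^n\Var g_n)$ is bounded below by an expression of the same form.
\end{proposition}

\begin{proposition}\label{pr:high}
Let $\gb\in I$, let $n\le n(\gb)$ be finite, and assume $\mu_n\ge u_n^{3/4}/4$. Then
\[
c\,(bt)^n\le\gb\chi(\gb)\le C(bt)^nu_n^{-3/4}.
\]
\end{proposition}

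\subsection{The critical trajectory}
Suppose that $j<n(\gb)$ and $|\mu_j|\ge u_j^{3/4}/2$. By Proposition~\ref{pr:flow}, $\mu_j/u_j^{3/4}$ then keeps its sign and grows geometrically until time $n(\gb)$. Therefore the set of $\gb\in I$ that exit with $\mu>0$ is open in $I$, and so is the set that exit with $\mu<0$. These two sets are disjoint and non-empty. Hence there is $\gb_*\in I$ with $n(\gb_*)=\infty$. At $\gb_*$ we may let $n\to\infty$ in the definition of $e_j$, and so $|\mu_j|\le Cu_j$.

Define
\[
u_j^*=\begin{cases}\sqrt{8/(9ABj)}&p<1,\ d=4,\\ \sqrt{16\gep/(9AB)}&p<1,\ d<4,\end{cases}\qquad
u_j^*=\begin{cases}2/(3Bj)&p=1,\ d=4,\\ 2\gep/(3B)&p=1,\ d<4.\end{cases}
\]

\begin{lemma}\label{lem:asym}
For every $\delta>0$ there are $j_0$ and a neighborhood of $\gb_*$ in which, for $j_0\le j\le n(\gb)$,
\[
|u_j/u_j^*-1|+|\vr_j-\mathbf 1_{p<1}|\le\delta+C\gep^{1/4}.
\]
\end{lemma}

\begin{proof}
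By \eqref{eq:dom}, the sum of the $e_j$ over $j_0\le j<n$ is at most $o(1)+C\gep^{3/8}$ as $j_0\to\infty$, uniformly in $\gb$ and $n$. So these terms perturb $\log u$ and $\vr$ by an amount that the statement allows. Also, \eqref{eq:u} gives $u_j\ge c/(\nu+j)$, so that $\sum_j u_j$ diverges.

If $p=1$ then $\vr_j=O(u_j)$ by \eqref{eq:ident}, and the claim follows from \eqref{eq:u}.

Let $p<1$. We first show that at $\gb_*$ we have $\vr_j>1/2$ for some $j$. This step is Harris' argument, in the form given in \cite{CCFS}. Suppose the contrary. Then \eqref{eq:u} gives $\limsup u_j\le C\gep$. If $\vr_j$ exceeded a large multiple of $\sup_{i\ge j}u_i$ at some late time, \eqref{eq:rho} would drive it above $1/2$. Hence $\limsup|\vr_j|\le C\gep$, and $u_j$ behaves as in the pure model: $u_j\sim2/(3Bj)$ if $d=4$, and its limit points are $(1+O(\gep))2\gep/(3B)$ if $d<4$. The last assertion of Proposition~\ref{pr:resp} now gives
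\[
\Var g_n\ge n^{-2/3+o(1)}\quad(d=4),\qquad\Var g_n\ge e^{\gep n/4}\quad(d<4,\ n\text{ large}).
\]
Both bounds contradict $\Var g_n\le Cu_n$.

By continuity, $\vr_j>1/2$ at the same time $j$ for all $\gb$ near $\gb_*$. From then on \eqref{eq:rho} keeps $\vr\ge1/4$ and gives
\begin{equation}\label{eq:attr}
|1-\vr_{j+1}|\le(1-cu_j)|1-\vr_j|+C(u_j^2+e_j).
\end{equation}
Together with \eqref{eq:dom} this yields $|1-\vr_j|\le o(1)+C\gep^{3/8}$. So \eqref{eq:ubar} becomes
\[
\log(\bar u_{j+1}/\bar u_j)=\gep-\tfrac9{16}AB\,\bar u_j^2\,\big(1+o(1)+O(\gep^{1/4})\big)+O(e_j).
\]
For $\gep=0$ the increments of $\bar u_j^{-2}$ are thus asymptotic to $9AB/8$, up to the effect of $e_j$. For $\gep>0$ the sequence is attracted to $u^*_j(1+O(\gep^{1/4}))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:chi}]
Take $\gb=\gb_*-\tau$ with $\tau>0$ small, and let $n$ be the minimum of $n(\gb')$ over $\gb'\in[\gb,\gb_*]$. This minimum is finite. Indeed, by \eqref{eq:D}, $D_j$ grows exponentially on $[\gb,\gb_*]$ for $j\le n$, while $\bbE g_j$ stays bounded. By continuity $n\to\infty$ as $\tau\to0$. By Lemma~\ref{lem:asym}, all the values of $u_n$ on $[\gb,\gb_*]$ are within a factor $2$ of each other.

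Some $\gb'$ in this interval has $|\mu_n(\gb')|>u_n(\gb')^{3/4}$. Now $\bbE g_n=\mu_n+O(u_n)$ is non-increasing in the inverse temperature, and it is $O(u_n)$ at $\gb_*$. It follows that $\mu_n(\gb')>0$, and then that $u_n^{3/4}/4\le\mu_n\le Cu_n^{3/4}$ at $\gb$. By Proposition~\ref{pr:high} and the mean value theorem, there is $\gb''\in[\gb,\gb_*]$ such that
\begin{equation}\label{eq:key}
\log\chi(\gb)=n\log(bt)+O(|\log u_n|),\qquad\log(1/\tau)=\log D_n(\gb'')+O(|\log u_n|).
\end{equation}
In particular $\chi(\gb)$ is finite and diverges as $\tau\to0$. Hence $\gb_c=\gb_*$.

It remains to insert Lemma~\ref{lem:asym} into \eqref{eq:D}. Let $d=4$. If $p<1$,
\[
n\log(bt)-\log D_n\sim\frac B4\sum_{j<n}u_j^*\sim\sqrt{\frac{2Bn}{9A}},\qquad n\sim\frac{2\log(1/\tau)}{\log b},
\]
and $4B/(9A\log b)=\mathtt c_b^2$. If $p=1$, the same difference is $(1/3+o(1))\log n$.

Let $d<4$. If $p<1$, the difference is asymptotically $n\big(\frac13\sqrt{B\gep/A}+O(\gep^{7/12})\big)$. If $p=1$, it is $n\big(\gep/3+O(\gep^{7/6})\big)$. Since $\log(bt)=\frac12\log b+O(\gep)$ and $\gep=\frac{4-d}d\log b$, the theorem follows from \eqref{eq:key}.
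\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:self}]
Combine \eqref{eq:obs}, \eqref{eq:ident} and Lemma~\ref{lem:asym} at $\gb_*$. For $d=4$ we have $s^2=b$ and $b^2AB=\mathtt a_b$, and these identities hold up to $O(\gep)$ in general.
\end{proof}

\section{One-block estimates (proof of Lemma~\ref{lem:one})}\label{sec:one}

Let $\la\cdot\ra_{U,x}$ be the probability measure proportional to $\exp(-U(z)-(z-\gl x)^2/2\tb)\,dz$. Under it, $|z|$ has a density on $(0,\infty)$ proportional to $\cosh(\gl xz/\tb)\exp(-U(z)-z^2/2\tb)$. Comparing logarithmic derivatives of densities, we see that $|z|$ is stochastically increasing in $|x|$, and that
\begin{equation}\label{eq:stoch}
|z|\preceq\gl|x|+m+\sqrt{\tb}\,|\xi|,\qquad|z|\preceq\frac{\gl|x|}{1+\tb r}+\sqrt{\frac{\tb}{1+\tb r}}\,|\xi| .
\end{equation}
The second bound requires $1+\tb r>0$, and it uses only that $U'(z)\ge rz$ for $z\ge0$.

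Since $TU(x)=tx^2/2\tb-\log\la e^{\gl xz/\tb}\ra_{U,0}$, we have $r(TU)=t\,\tb^{-2}(\tb-\la z^2\ra_{U,0})$. So \eqref{eq:stoch} gives
\begin{equation}\label{eq:rlow}
r(TU)\ge-Cm(1+m),\qquad r(TU)\ge\psi(r):=\frac{tr}{1+\tb r}\quad\text{if }1+\tb r>0 .
\end{equation}

\medskip\noindent{\it Step 1: the quantity $m$.}
We have $(TU)'(x)=\gl\la U'\ra_{U,x}$. The function $U'$ is odd, and for $x\ge0$ the density at $z>0$ is at least the density at $-z$. Hence $m(TU)\le\gl m(U)$. As $m$ is subadditive, the first bound in (i) follows.

For any admissible $U$,
\[
\log\Big(1+x^2\sum_j\zeta_j\Big)\le\log\la e^{x\Phi}\ra\le sx^2/2+m|x|.
\]
The choice $x=1/(1+m)$ gives $\sum_j\zeta_j\le C(1+m^2)$. Therefore
\begin{equation}\label{eq:crude}
|a_{2k}|\le C(1+m^2)^k\quad(k\le4),\qquad\sn\le C(1+m^2).
\end{equation}

If $\sn\le1/8$, then $|e^{-U}-1|\le(|r|x^2+ax^4)e^{x^2/16}$. Thus $\ell\le C\sn$ in all cases, and $X\le C(\sn+m^2)$.

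Put $\pi_i=\sum_j\zeta_j^i$. By \eqref{eq:LY} and the Cauchy--Schwarz inequality, for $x\ge0$,
\[
U'(x)\ge rx+\frac{2\pi_2^2\,x^3}{\pi_2+\pi_3x^2}\ge rx+\min\big(\pi_2x^3,\ \pi_2^2x/\pi_3\big).
\]
If $|ra_6|\le a^2$ then $|r|\le\pi_2^2/\pi_3$, and so $m^2\le|r|^3/\pi_2=12|r|^3/a$. This proves (ii).

\medskip\noindent{\it Step 2: the expansion.}
Let $\sn\le\eta$, with $\eta$ small. Then $-U\le\eta z^2/2$ and $|U|\le C\sn(z^2+z^4)$. Also, $U$ differs from its Taylor polynomial of degree $8$ by at most $C\sn^{15/2}z^{10}$. Expanding $e^{-U}$ to sixth order, we find that the moments of $\la\cdot\ra_{U,0}$ agree with their formal expansions up to $O(\sn^7)$. The same is then true of $a_{2k}(TU)$, which is a polynomial in these moments. If $\sn>\eta$, the bound in (iii) follows from \eqref{eq:crude}. The two explicit formulas in (iii) are the lowest terms of the expansion.

The terms of $F_{2k}$ are indexed by connected Feynman graphs with $2k$ external legs. If the vertices have degrees $d_i$, then $2k\le2+\sum_i(d_i-2)$. So every term has weight at least $2k-2$. For $k\ge2$, the terms of weight exactly $2k-2$ are $t^ka_{2k}$ and products of lower coefficients, namely $a^2$ for $k=3$, and $aa_6$ and $a^3$ for $k=4$. Choosing first $\delta_1$ and then $\eta$ small, we obtain
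\begin{equation}\label{eq:ncontr}
\sn(TU)\le\gl\,\sn(U)\qquad\text{if }\sn(U)\le\eta .
\end{equation}

\medskip\noindent{\it Step 3: potentials that are not small.}
By Step 1, the admissible potentials with $m\le1$ are holomorphic and uniformly bounded on a fixed disk. If $\ell\to0$ along a sequence of them, then every subsequential limit is constant on a real interval, so $\sn\to0$. Consequently $\sn>\eta$ implies $\ell+m^2\ge c$. With \eqref{eq:crude} and \eqref{eq:ncontr} this gives, in all cases,
\begin{equation}\label{eq:n}
\sn(TU)\le\gl\,\sn(U)+C(\ell(U)+m(U)^2).
\end{equation}

Suppose now that $m(U_i)\le1$ for all $i$, and write $f_i=f_{U_i}$. Then $ce^{-sx^2/2}\le f_i\le Ce^{|x|}$, and $f_{U^+}=F/\Gamma(F)$ with $F=\prod_i\cP f_i$ and $\Gamma(F)\geq c$. Since $f_1$ is even, $\|\cP f_1-1\|_2\le t\,\ell(U_1)$. Nelson's inequality \cite{Ne} states that $\cP$ is a contraction from $L^2(\Gamma)$ to $L^{1+1/t}(\Gamma)$. By H\"older's inequality and telescoping,
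\[
\|F-\cP f_1\|_2\le C\sum_{i\ge2}\ell(U_i),
\]
and the same bound holds for $|\Gamma(F)-1|$. If instead some $m(U_i)$ exceeds $1$, we just use $\ell(U^+)\le\ell_0$. In both cases
\begin{equation}\label{eq:l}
\ell(U^+)\le t\,\ell(U_1)+C\sum_{i\ge2}\ell(U_i)+C\sum_im(U_i)^2 .
\end{equation}
Finally, $m(U^+)^2\le\gl m(U_1)^2+C\sum_{i\ge2}m(U_i)^2$, and $\sn$ is subadditive. Adding this to \eqref{eq:n} and \eqref{eq:l}, with $K_1$ and then $K_2$ large, proves (i) with $\theta=\sqrt\gl$.\qed

\section{The two-loop estimates (proof of Proposition~\ref{pr:flow})}\label{sec:two}

We write $|F|$ for the sum of the absolute values of the coefficients of $F$. We prove by induction on $n\le n(\gb)$ that
\begin{equation}\label{eq:IH}
\begin{gathered}
0<u\le\delta_2,\qquad-1\le\vr\le3,\qquad|Q_6|\le K_3u^2,\qquad|Q_{\ge8}|\le K_4u^3,\\
\|X\|_k\le K_5h,\qquad\bbE e^{\Theta m}\le2 .
\end{gathered}
\end{equation}
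The constants are chosen in the order $K_3,K_4,K_5,\delta_2$. Since $\Delta Q=(u/2-v)q_2$, these bounds imply \eqref{eq:ident}. They also give
\begin{equation}\label{eq:high}
\bbE|a_6|=O(u^2),\qquad\bbE a_8=O(u^3),\qquad\Var a=O(u^3),
\end{equation}
with constants that depend only on $K_3$ and $K_4$.

\medskip\noindent{\it Step 1: the initial condition.}
Each $a_{2i}(U_0)$ is an affine function of $\cN$ with slope $O(\nu^{-i})$, and the cumulants of $\cN$ are $O(\nu)$. So a monomial of degree $2j\ge4$ in $\cU_0$ has a coefficient $O(\nu^{1-j})$. For $\gb\in I$ and $\nu$ large we find
\[
\mu_0=s-\nu\phi^2+O(1/\nu),\qquad u_0\sim2s^2/\nu,\qquad\vr_0=2(1-p)+o(1).
\]
This gives the claim about the endpoints of $I$. By Bernstein's inequality, $|r|/h$ has bounded exponential moments of any fixed order. Moreover $\sn\le C(|r|+h)$ and
\[
m=\phi^{-1}\sup_{y\ge0}\big((s-r)\tanh y-sy\big)\le Ch^{-1}\min(|r|,|r|^{3/2}).
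\]
Thus \eqref{eq:IH} holds for $n=0$.

In Steps 2--4 we assume \eqref{eq:IH} up to a time $n<n(\gb)$. In particular $|\mu|\le u^{3/4}$.

\medskip\noindent{\it Step 2: the recursion for $\cU$.}
Let $\tilde a_0,\tilde a_2,\dots$ be the Taylor coefficients of $-\log\cP e^{-U}$, as formal series in $r,a,a_6,a_8$ graded by weight. For every integer $L$,
\[
\exp\Big(-\sum_{i\ge0}\tilde a_{2i}\frac{q_{2i}}{(2i)!}\Big)=\cP^{\otimes L}\exp\Big(-\sum_{i=1}^4a_{2i}\frac{q_{2i}}{(2i)!}\Big).
\]
In each weight both sides are polynomials in $q_0,q_2,\dots$. They agree for all $L$, so they agree identically, and we may put $q_0=0$.

Now take expectations weight by weight, take logarithms, and discard the terms of weight at least $7$. A product of moments of total weight $w$ is $O(h^w)$. By Lemma~\ref{lem:one}(iii), with $k\ge42$, and because cumulants add over independent copies, we get
\begin{equation}\label{eq:cum}
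\cU^+=b\sum_{j=1}^6\frac{(-1)^{j-1}}{j!}\,\kappa_j(\cU,\dots,\cU)+O(u^{7/2}).
\end{equation}
Here $\kappa_j$ is the $j$-th joint cumulant with respect to the kernel $\cP^{\otimes L}$, and the error is coefficientwise.

For homogeneous $F$ we have $\cP\!:\!F\!:\,=\gl^{\deg F}\!:\!F\!:$. So Wick's theorem gives
\begin{equation}\label{eq:wick}
\begin{gathered}
\kappa_j(:\!F_1\!:,\dots,:\!F_j\!:)=\sum_{\mathcal G}w(\mathcal G)\,\gl^{\deg F_{\mathcal G}}:\!F_{\mathcal G}\!:\,,\\
w(\mathcal G)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\;t^{\operatorname{cut}(\pi)} .
\end{gathered}
\end{equation}
The first sum is over connected multigraphs without loops on $\{1,\dots,j\}$. The polynomial $F_{\mathcal G}$ is obtained by contracting one pair of derivatives per edge and dividing by the factorials of the edge multiplicities. The second sum is over partitions of the vertices, and $\operatorname{cut}(\pi)$ is the number of edges that join different parts.

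For two vertices joined by $i$ edges, $w=1-t^i$, and we write $\{F,G\}_i$ for the contraction. For three quartic vertices and four external legs there are three kinds of graphs. In the table, subscripts on $Q$ denote derivatives and repeated indices are summed.
\[
\begin{array}{c|c|c|c}
\text{multiplicities}&\text{labelings}&F_{\mathcal G}&w(\mathcal G)\\ \hline
(2,2,0)&3&H_1=\frac14Q_{ijkl}Q_{ij}Q_{kl}&(1-t^2)^2\\[1mm]
(3,1,0)&6&H_2=\frac16Q_{ijkl}Q_{ijk}Q_l&(1-t)(1-t^3)\\[1mm]
(2,1,1)&3&H_3=\frac12Q_{ij}Q_{ikl}Q_{jkl}&1-t^2-2t^3+2t^4
\end{array}
\]
Recall that $bt^2=e^\gep$, and that a connected graph has degree at most $2+\sum_i(\deg F_i-2)$. Sorting \eqref{eq:cum} by degree, we obtain
\begin{align}
Q_2^+&=bt\big(Q_2-\tfrac12(1-t^3)\{Q,Q\}_3\big)+O(u|\mu|+\mu^2+u^3),\label{eq:Q2}\\
Q_6^+&=e^\gep t\big(Q_6-\tfrac12\tb\{Q,Q\}_1\big)+O(u^2|\mu|+u^3),\label{eq:Q6}\\
e^{-\gep}Q^+&=Q-\tfrac12B\{Q,Q\}_2-(1-t^3)\{Q,Q_6\}_3-\tb\{Q,Q_2\}_1+\tfrac12B^2H_1\notag\\
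&\quad+\tb(1-t^3)H_2+\tfrac12(1-t^2-2t^3+2t^4)H_3+O(u^2|\mu|+u\mu^2+u^{7/2}).\label{eq:Q4}
\end{align}
In addition, $|Q_{\ge8}^+|\le e^\gep t^2|Q_{\ge8}|+C(1+K_3)u^3+o(u^3)$ as $u\to0$.

It follows that $u^+/u$ is close to $1$ and that $\mu^+=bt\mu+O(u^{3/2})$. It also follows that the bounds on $Q_6$ and $Q_{\ge8}$ in \eqref{eq:IH} are reproduced, for suitable $K_3$ and $K_4$ that do not depend on $K_5$.

\medskip\noindent{\it Step 3: the moment bounds.}
Fix $\delta>0$. By \eqref{eq:ident}, \eqref{eq:high} and Markov's inequality, there is $K$ such that, with probability at least $1-\delta$,
\[
|r|\le Kh,\qquad u/2\le a\le2u,\qquad|a_6|\le Ku^2,\qquad a_8\le Ku^3.
\]
On this event $|ra_6|\le a^2$, so Lemma~\ref{lem:one}(ii) gives $X\le x_0h$. The constant $x_0$ does not depend on $K_5$.

Let $X_{(2)}$ be the second largest of the $X(U^{(i)})$. By independence, $\bbE X_{(2)}^k\le(x_0h)^k+b^2\delta\,\bbE X^k$. Apply Lemma~\ref{lem:one}(i), taking as $U_1$ the sub-block with the largest $X$. This yields
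\[
\|X^+\|_k\le\big(\theta b^{1/k}+C(b^2\delta)^{1/k}\big)\|X\|_k+Cx_0h .
\]
Take $k$ large, then $\delta$ small, then $K_5$ large. The bound $\|X^+\|_k\le K_5h^+$ follows.

Next, by Lemma~\ref{lem:one}(i) and H\"older's inequality, for any $\delta>0$,
\[
\bbE e^{\Theta m^+}\le\big(\bbE e^{\Theta\gl m}\big)^b\le\big(e^{\Theta\delta}+2\,\bbP(m>\delta)^{1-\gl}\big)^b.
\]
Since $\bbE m^2\le K_5h$, the right-hand side is at most $2$ if $\delta$ and then $\delta_2$ are small.

\medskip\noindent{\it Step 4: the flow of $u$ and $v$.}
We now use $n+1$ as the final time in the definition of $e_j$. The recursion \eqref{eq:Q2} is expanding, and we solve it backward from time $n+1$, where $|\mu|\le Cu^{3/4}$. The recursion \eqref{eq:Q6} is contracting, and we solve it forward from time $0$. In one step $Q$ changes by $O(u(\gep+u+|\mu|))$. So at each time $j\le n$,
\begin{equation}\label{eq:slave}
\begin{aligned}
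Q_2&=\frac{1-t^3}{2\tb}\{Q,Q\}_3+O(u^3+\gep u^2+e_j),\\
Q_6&=-\frac t2\{Q,Q\}_1+O(u^3+\gep u^2+ue_j).
\end{aligned}
\end{equation}
In particular $|\mu_j|\le C(u_j^2+e_j)$. By the Leibniz rule,
\[
\{Q,\{Q,Q\}_3\}_1=2H_2,\quad\{Q,\{Q,Q\}_1\}_3=2H_2+2H_3,\quad\{Q,\{Q,Q\}_2\}_2=2H_1+H_3 .
\]
Insert \eqref{eq:slave} into \eqref{eq:Q4}. The coefficient of $H_2$ is $(1-t^3)(t-1+\tb)=0$. The coefficient of $H_3$ is $B(1+2t)/2$. Eliminating $H_1$ by the third identity, we arrive at
\begin{equation}\label{eq:normal}
e^{-\gep}Q^+=Q-\frac B2\{Q,Q\}_2+\frac{B^2}4\{Q,\{Q,Q\}_2\}_2+\frac{AB}4H_3+O(u^{7/2}+\gep u^3+ue_j).
\end{equation}

To evaluate these terms, introduce the matrices $E_1=\operatorname{diag}(\varphi_i^2)$, $E_2=(\varphi_i\varphi_j)$ and $E_3=q_2\,\mathrm{Id}$. At $q_0=0$ their Hilbert--Schmidt products are
\[
E_1\cdot E_1=E_1\cdot E_2=q_4,\qquad E_1\cdot E_3=E_2\cdot E_2=E_2\cdot E_3=q_2^2,\qquad E_3\cdot E_3=0.
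\]
Differentiating $Q$, we get
\[
(Q_{ij})=\tfrac u2E_1-vE_2-\tfrac v2E_3,\qquad(Q_{ikl}Q_{jkl})=(u^2-4uv)E_1+(6v^2-2uv)E_2+2v^2E_3 .
\]
Hence
\begin{align*}
\tfrac12\{Q,Q\}_2&=\tfrac32u(u-4v)\,\frac{q_4}{24}-v(u-4v)\,\frac{q_2^2}8,\\
H_3&=(6u^3-48u^2v+84uv^2)\,\frac{q_4}{24}-(2u^2v-24uv^2+44v^3)\,\frac{q_2^2}8 .
\end{align*}
The first line, with \eqref{eq:normal}, gives \eqref{eq:u} and \eqref{eq:rho}.

The quadratic terms cancel in $\log\bar u=\log(64v^3/u^2)$. On the line $u=4v$ we have $\{Q,Q\}_2=0$, and the two brackets in $H_3$ equal $-48v^3$ and $-20v^3$. So on this line the cubic terms change $\log\bar u$ by
\[
\frac{AB}4\big(3\cdot(-20)-2\cdot(-12)\big)v^2=-\frac9{16}ABu^2 .
\]
Off the line there is an additional error $O(u^2|1-\vr|)$. This proves \eqref{eq:ubar}.

\medskip\noindent{\it Step 5: the couplings stay small.}
The sum of the $e_j$ is at most $C\delta_2^{3/4}$. By \eqref{eq:rho}, $\vr$ stays below $3$. Since $\Var r\ge0$, \eqref{eq:ident} gives $\vr\ge-Cu$.

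Until $\vr$ first exceeds $1/2$, \eqref{eq:u} gives $\log(u^+/u)\le\gep-cu+Ce_j$. Therefore $u_j\le C((\nu+j)^{-1}+\gep)$ in this phase. Afterwards $\vr\ge1/4$, and \eqref{eq:rho} gives \eqref{eq:attr}. Put $\mathcal L=\log\bar u+K\bar u|1-\vr|$, with $K$ large. Then \eqref{eq:attr} and \eqref{eq:ubar} give
\[
\mathcal L^+-\mathcal L\le2\gep-cu^2+Ce_j .
\]
Since $\mathcal L=\log u+O(1)$, we obtain the first bound in \eqref{eq:dom}, with a constant that does not depend on $\delta_2$. For $\nu$ large and $\gep$ small this bound is less than $\delta_2$, and the induction is complete.\qed

\section{Estimates along a branch (proof of Proposition~\ref{pr:resp})}\label{sec:branch}

\subsection{Reduction to one site}
Fix a site, declare it occupied, and multiply its spin by $\kappa\in[0,1]$. Let $\hat U_n$ be the potential of the $n$-block that contains it, and let $Y_n=-\partial_\kappa\hat U_n$. Write $\cK_UY(x)=\la Y\ra_{U,x}$. Then, up to additive constants,
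\[
\hat U_{n+1}=T\hat U_n+\sum_{i\ge2}TU_n^{(i)},\qquad Y_{n+1}=\cK_{\hat U_n}Y_n,\qquad Y_0(x)=\phi x\tanh(\kappa\phi x).
\]
Since $|z|$ is stochastically increasing in $|x|$, each $Y_n$ is even and non-decreasing on $[0,\infty)$. Therefore
\[
y(Y_n):=\Gamma(Y_n'')=\Gamma(xY_n')\ge0.
\]
Set $\alpha_n(\kappa)=\bbE y(Y_n)$.

Changing $\gb$ amounts to rescaling all the spins. Also, $\Var g_n\ge\sum_x\Var\bbE[g_n\,|\,\go_x]$. These two facts give
\begin{equation}\label{eq:red}
D_n=\frac{\nu b^n}{2\gb}\,\alpha_n(1)\ge0,\qquad\Var g_n\ge(1-p)\,\nu b^n\Big(\int_{1/2}^1\alpha_n(\kappa)\,d\kappa\Big)^2 .
\end{equation}
So it suffices to prove that, uniformly for $\kappa\in[1/2,1]$ and $j<n$,
\begin{equation}\label{eq:goal}
\alpha_{j+1}/\alpha_j=t\big(1-B(u_j/2-v_j)+O(u_j^{7/6}+\gep u_j+e_j)\big).
\end{equation}

\subsection{Two lemmas}
Fix $\eta_1\in(0,1/2]$ with $e^{\eta_1^2/2}\le t^{-1/2}$. For even $Y$ put
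\[
|Y|_4=\sup_x\frac{|Y''''(x)|}{\cosh(\eta_1x)},\qquad\|Y\|=|y(Y)|+|Y|_4 .
\]
Then $|Y(x)-Y(0)|\le C\|Y\|\cosh(\eta_1x)$.

\begin{lemma}\label{lem:K}
For every block potential $U$ we have $\|\cK_UY\|\le Ce^m\|Y\|$, and
\begin{align*}
y(\cK_UY)&=t\,y(Y)\big(1-2\tb r+3\tb^2r^2-\tfrac12\tb(3+t)a\big)+O\big(e^m(X|Y|_4+X^3\|Y\|)\big),\\
|\cK_UY|_4&\le t^{3/2}|Y|_4+Ce^m\big(X|Y|_4+(X^2+X^3)\|Y\|\big).
\end{align*}
\end{lemma}

\begin{proof}
The $x$-derivatives of $\cK_UY$ are constant multiples of joint cumulants of $Y(z),z,\dots,z$. By \eqref{eq:stoch}, those of order at most $4$ are bounded by
\[
C\|Y\|(1+|x|+m)^4e^{\eta_1(\gl|x|+m)}\le Ce^m\|Y\|\cosh(\eta_1x).
\]
This proves the first bound. It also proves the other two when $\sn>\eta$.

For $\sn\le\eta$, expand $\cK_{\rho U}Y$ to second order in $\rho\in[0,1]$. Each $\rho$-derivative inserts one more argument $-U(z)$ into the cumulants. We bound them as before, now using the second part of \eqref{eq:stoch} and $\gl/(1-\tb\eta)<1$. With the Taylor bounds that follow \eqref{eq:LY}, this gives
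\[
\cK_U=\cP+r\cK^{(1)}+r^2\cK^{(2)}+a\cK^{(3)}+O(\sn^3)
\]
in operator norm for $\|\cdot\|$, where the $\cK^{(i)}$ are fixed bounded operators.

We have $y(\cP Y)=ty(Y)$ and $|\cP Y|_4\le t^{3/2}|Y|_4$. Write $Y=y(Y)x^2/2+Y^\perp$, so that $\|Y^\perp\|=|Y|_4$. It remains to compute the action on $x^2/2$.

If $U=rx^2/2$, then $\cK_U(x^2/2)=t(1+\tb r)^{-2}x^2/2$ up to a constant. This identifies $\cK^{(1)}(x^2/2)$ and $\cK^{(2)}(x^2/2)$, which are quadratic. For $z$ Gaussian with mean $\gl x$ and variance $\tb$, we have, up to a constant,
\[
\cK^{(3)}(x^2/2)=-\tfrac1{48}\operatorname{cov}(z^2,z^4)=-\tfrac1{48}\big(8\tb t^2x^4+36\tb^2tx^2\big).
\]
The value of $y$ on this function is $-t\tb(3+t)/2$.
\end{proof}

In a rare block the factor $e^m$ can be large. It is compensated by the weight
\[
\Psi_j(U)=(1+X(U)/h_j)^{k_1}e^{\Theta m(U)} .
\]

\begin{lemma}\label{lem:drift}
Given $\delta_3>0$, take $k_1\geq30$ large and then $k\ge k_1/(1-\gl)$. For $j<n(\gb)$ and every deterministic block potential $U$,
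\[
e^{2m(U)}\,\bbE\,\Psi_{j+1}\Big(TU+\sum_{i\ge2}TU_j^{(i)}\Big)\le\delta_3\Psi_j(U)+C .
\]
\end{lemma}

\begin{proof}
Fix $\theta'\in(\theta,1)$, and write $X_i,m_i$ for the sizes of $U^{(i)}_j$. We use Lemma~\ref{lem:one}(i), the inequality $2+\Theta\gl\le\Theta$, and the fact that $h_{j+1}/h_j$ is close to $1$. The left-hand side is at most
\[
e^{\Theta m(U)}\,\bbE\Big[\Big(\big(\theta'(1+X(U)/h_j)\big)^{k_1}+C_{k_1}\big(1+\textstyle\sum_{i\ge2}X_i/h_j\big)^{k_1}\Big)\prod_{i\ge2}e^{\Theta\gl m_i}\Big].
\]
By \eqref{eq:mom} and H\"older's inequality, this is at most $2^b\theta'^{\,k_1}\Psi_j(U)+Ce^{\Theta m(U)}$. The first term is at most $\delta_3\Psi_j(U)/2$ for $k_1$ large. So is the second when $X(U)/h_j$ exceeds a large constant. Otherwise $m(U)^2\le Ch_j$, and the second term is bounded.
\end{proof}

\subsection{Proof of \eqref{eq:goal}}
Let $E_j=\bbE[\|Y_j\|\Psi_j(\hat U_j)]$ and $E_j'=\bbE|Y_j|_4$. By H\"older's inequality, for $i\le10$,
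\begin{equation}\label{eq:holder}
\bbE[e^mX^i\|Y_j\|]\le h_j^iE_j,\qquad\bbE[e^mX^i|Y_j|_4]\le h_j^i(E_j')^{2/3}E_j^{1/3},
\end{equation}
where $m$ and $X$ refer to $\hat U_j$. The blocks $U_j^{(i)}$, $i\ge2$, are independent of $(\hat U_j,Y_j)$. So for $\delta_3$ small the two lemmas give
\begin{gather*}
E_{j+1}\le\tfrac t4E_j+C(\alpha_j+E_j'),\qquad|\alpha_{j+1}-t\alpha_j|\le Ch_jE_j,\\
E_{j+1}'\le t^{3/2}E_j'+C\big(h_j(E_j')^{2/3}E_j^{1/3}+h_j^2E_j\big).
\end{gather*}
At time $0$ we have $\alpha_0\asymp\phi^2$ and $|Y_0|_4\le C\phi^4$. Also $\bbE\Psi_0(\hat U_0)\le C$, as in Step 1 of Section~\ref{sec:two}. By induction, choosing $K_6$ and then $K_7$ large,
\begin{equation}\label{eq:E}
E_j\le K_6\alpha_j,\qquad E_j'\le K_7u_j\alpha_j .
\end{equation}

Define the biased average $\sbi F_j=\bbE[y(Y_j)F(\hat U_j)]/\alpha_j$. By Lemma~\ref{lem:K}, \eqref{eq:holder} and \eqref{eq:E},
\begin{equation}\label{eq:ratio}
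\alpha_{j+1}/\alpha_j=t\big(1-2\tb\sbi r_j+3\tb^2\sbi{r^2}_j-\tfrac12\tb(3+t)\sbi a_j+O(h_j^{7/3})\big).
\end{equation}
The biased averages obey closed recursions. To get them, multiply the formula for $y(\cK_UY)$ by the formulas in Lemma~\ref{lem:one}(iii), add the independent contribution of the other $b-1$ blocks, and use $\bbE r(U_{j+1})=O(h_j^{3/2})$:
\begin{align*}
\sbi{r^2}_{j+1}&=t^2\sbi{r^2}_j+(1-1/b)\Var r(U_{j+1})+O(h_j^{5/2}),\\
\sbi a_{j+1}&=t^2\sbi a_j+(1-1/b)\,\bbE a(U_{j+1})+O(h_j^3),\\
\sbi r_{j+1}&=t\big(\sbi r_j-3\tb\sbi{r^2}_j+\tfrac12\tb\sbi a_j\big)+(1-1/b)\,\bbE r(U_{j+1})+O(h_j|\sbi r_j|+h_j^3).
\end{align*}
These recursions are contracting. Their sources are given by \eqref{eq:ident} and vary slowly, and $1/b=t^2+O(\gep)$. The initial values are $O(u_0+|\mu_0|)$, because $Y_0$ is deterministic. Hence, up to errors $O(u_j^{5/4}+\gep u_j+e_j)$,
\[
\sbi{r^2}_j=v_j,\qquad\sbi a_j=u_j,\qquad\sbi r_j=(1-2t)v_j-u_j/2 .
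\]
Insert these values into \eqref{eq:ratio}. The coefficient of $v_j$ is $\tb(-2+4t+3\tb)=B$. The coefficient of $u_j$ is $\tb(1-(3+t)/2)=-B/2$. This is \eqref{eq:goal}.\qed

\section{Leaving the critical window (proof of Proposition~\ref{pr:high})}\label{sec:high}

The lower bound follows from \eqref{eq:obs} at $N=n$. For the upper bound, write $h=h_n$ and
\[
w(U)=s-r(U)\ge0,\qquad W(U)=\min(w,s)+K_8m^2 .
\]
If $w\le s$, then $U$ is convex and $m=0$. Hence $W\le w+CW^2$. By Lemma~\ref{lem:one}(ii) we also have $w\le CW$.

\medskip\noindent{\it Step 1: from a small $W$ to a finite susceptibility.}
We have $w(U^+)=\sum_i(s/b-r(TU_i))$ and $\psi(s)=s/b$. If $w\le s$, then \eqref{eq:rlow} gives
\[
\frac sb-r(TU)\le\frac w{b(bt-\tb w)}\le\frac wb .
\]
If $w>s$, it gives $s/b-r(TU)\le ts+Cm^2$, since $1/b<t$. Together with Lemma~\ref{lem:one}(i), for $K_8$ large, these bounds imply
\[
W(U^+)\le t^{9/10}W(U_1)+C\sum_{i\ge2}W(U_i),\qquad\bbE w^+\le\frac{\bbE w}{bt}+C\,\bbE W^2 .
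\]

Fix $k_2\ge4$ with $t^{9/10}b^{1/k_2}<t^{4/5}$, and put $z=\|W\|_{k_2}$ and $x=\bbE w$. The second largest of $b$ independent copies of $W$ has $L^{k_2}$ norm at most $C\|W\|_{k_2/2}$. By interpolation, this is at most $\delta z+C_\delta\bbE W$ for any $\delta>0$. Therefore
\[
z^+\le t^{4/5}z+C(x+z^2),\qquad x^+\le x/(bt)+Cz^2 .
\]
Recall that $1/(bt)\le t$. There is thus a constant $\delta_4>0$ with the following property. If $z\le\delta_4$ at some level $n'$, then $z+Kx$ contracts by $t^{3/4}$ at each later step, for a suitable $K$. Since $bt\cdot t^{3/2}<1$, the second recursion then gives $x\le C(bt)^{-j}$ at level $n'+j$. By \eqref{eq:obs}, we conclude that $\gb\chi(\gb)\le C(bt)^{n'}$.

\medskip\noindent{\it Step 2: reaching a small $W$.}
It remains to show that $z\le\delta_4$ at a level $n+J$ with $(bt)^J\le Ch^{-3/2}$. Let $\bar r_j=(bt)^j\,\bbE r(U_n)$. By assumption and \eqref{eq:ident}, $\bar r_0\asymp h^{3/2}$. Let $J_1$ be the first $j$ with $\bar r_j\ge h^{4/5}$.

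The map $b\psi$ is increasing on $[0,s]$. It has an unstable fixed point at $0$, with slope $bt$, and a stable one at $s$. Let $J_2$ be the number of iterations it needs to bring $h^{4/5}/2$ above $s-\delta_4/2$. Then $J=J_1+J_2$ satisfies $(bt)^J\le Ch^{-3/2}$, and so $b^J\le Ch^{-3}$.

For an $(n+j)$-block, let $r^{\rm lin}$ be $t^j$ times the sum of $r(U_\Lambda)$ over its $n$-blocks $\Lambda$. By \eqref{eq:mom} and the Marcinkiewicz--Zygmund inequality, for $j\le J$ and $\gep$ small,
\[
\|r^{\rm lin}-\bar r_j\|_k\le Ce^{\gep j/2}h\le Ch^{19/20}.
\]
Fix an $(n+J)$-block. Let $\Omega$ be the event that $|r^{\rm lin}-\bar r_j|\le h^{9/10}$ for all its sub-blocks of level $n+j$ with $0\le j\le J_1$. Then $\bbP(\Omega^c)\le Ch^{k/20-3}$.

We have $\psi(r)\ge tr-2r^2$ for $r\ge-1/2$. So on $\Omega$, by \eqref{eq:rlow} and induction on $j\le J_1$, every sub-block of level $n+j$ satisfies $r\ge r^{\rm lin}-\epsilon_j$, where
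\[
\epsilon_0=0,\qquad\epsilon_{j+1}=bt\,\epsilon_j+C(\bar r_j^2+h^{9/5}).
\]
This recursion gives $\epsilon_j\le Ch^{3/10}\bar r_j$. Hence all sub-blocks of level $n+J_1$ have $r\ge h^{4/5}/2$. Applying \eqref{eq:rlow} another $J_2$ times, we find that $W\le\delta_4/2$ at level $n+J$ on $\Omega$.

Off $\Omega$ we use the subadditivity of $m$, which gives $\|W\|_{2k_2}\le Cb^{2J}\le Ch^{-6}$ if $k\ge 2k_2$. Therefore
\[
z\le\delta_4/2+Ch^{-6}\,\bbP(\Omega^c)^{1/(2k_2)}\le\delta_4,
\]
provided $k$ was chosen large compared with $k_2$.\qed

\section{The specific heat (proof of Theorem~\ref{th:C})}\label{sec:C}

In this section $\gb=\gb_c$, and constants in the final bounds may depend on $p,R,d$. Let $\cY_\Lambda=-\partial_\gb U_\Lambda$, and write $\cY_n$ for an $n$-block. Up to an additive constant, $\cY^+=\sum_i\cK_{U^{(i)}}\cY^{(i)}$.

\medskip\noindent{\it Step 1: a second moment bound.}
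The function $\cY_n$ is the sum, over occupied sites, of the functions $Y_n/(2\gb)$ of Section~\ref{sec:branch} with $\kappa=1$. So \eqref{eq:E} gives $\bbE[\|\cY_n\|\Psi_n]\le CD_n$.

Put $M_n=\bbE\|\cY_n\|^2$ and $M_n'=\bbE[\|\cY_n\|^2\Psi_n]$. By Lemma~\ref{lem:K},
\[
\|\cK_UY\|\le\big(t+Ce^m(X+X^3)\big)\|Y\|.
\]
Expanding the square of the sum over the $b$ independent sub-blocks, we get
\[
M_{n+1}\le bt^2M_n+Ch_nM_n'+CD_n^2 .
\]
On the other hand, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:drift} with $\delta_3$ small, $M_{n+1}'\le M_n'/2+CM_n$. So for a small $\delta>0$,
\[
M_{n+1}+\delta M_{n+1}'\le\tfrac32(M_n+\delta M_n')+CD_n^2 .
\]
By \eqref{eq:goal} and $(bt)^2\ge b\ge2$, we have $D_{n+1}^2\ge\frac74D_n^2$. We conclude that $M_n'\le CD_n^2$.

\medskip\noindent{\it Step 2: decomposition of the specific heat.}
Let $Z_\Lambda(x)$ be the partition function of the block $\Lambda$ multiplied by $e^{-U_\Lambda(x)}$. By \eqref{eq:HS}, $Z_{\Lambda^+}$ is a $\gb$-independent multiple of $\prod_i\cP Z_{\Lambda^{(i)}}$. Also $\partial_\gb\log Z_\Lambda$ equals $\cY_\Lambda$ up to an additive constant. So $\mathcal H_\Lambda=\partial_\gb^2\log Z_\Lambda$ satisfies
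\begin{equation}\label{eq:H}
\mathcal H_{\Lambda^+}(x)=\sum_{i=1}^b\Big(\cK_{U^{(i)}}\mathcal H_{\Lambda^{(i)}}(x)+\Var_{U^{(i)},x}\big(\cY^{(i)}\big)\Big).
\end{equation}
Moreover $\partial_\gb^2\log Z_{N,\go}=\mathcal H_{\Lambda_N}(0)$, and $|\mathcal H_\Lambda(x)|\le Ce^{|x|}$ for a $0$-block.

Iterate \eqref{eq:H}. Each $n$-block $\Lambda$ with $n<N$ contributes one variance, which is then averaged by the kernels of its ancestors. This variance is at most $C\|\cY_\Lambda\|^2\,\cK_{U_\Lambda}e^{|\cdot|}$. By \eqref{eq:stoch}, for $0\le\rho\le1$,
\begin{equation}\label{eq:exp}
\cK_Ue^{\rho|\cdot|}(x)\le e^{\rho(m+2)}e^{\gl\rho|x|}.
\end{equation}
Let $m_{n+j}$ refer to the $j$-th ancestor of $\Lambda$. By \eqref{eq:exp} and Jensen's inequality, the contribution of $\Lambda$ is at most
\[
C\|\cY_\Lambda\|^2\exp\Big(\sum_{j\ge0}\gl^jm_{n+j}\Big)\le C\|\cY_\Lambda\|^2\sum_{j\ge0}\gl^je^{\Theta m_{n+j}} .
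\]
Iterating Lemma~\ref{lem:drift}, we see that the conditional expectation of $e^{\Theta m_{n+j}}$, given the disorder in $\Lambda$, is at most $\Psi_n(U_\Lambda)+C$. The terms $\mathcal H_\Lambda$ of the $0$-blocks are bounded in the same way. With Step 1 we obtain
\begin{equation}\label{eq:Cup}
\mathcal C_N(\gb_c)\le C+C\sum_{n<N}b^{-n}D_n^2 .
\end{equation}

\medskip\noindent{\it Step 3: conclusion.}
Let $p<1$. By \eqref{eq:D} and Lemma~\ref{lem:asym}, for $n$ large, $b^{-n}D_n^2$ is at most $e^{-c\sqrt n}$ if $d=4$, and at most $e^{-c\sqrt\gep\,n}$ if $d<4$. So \eqref{eq:Cup} is bounded in $N$.

Let $p=1$. Everything is now deterministic, and $X(U_n)\le Ch_n$. By \eqref{eq:E}, $y(\cY_n)=D_n$ and $|\cY_n|_4\le Cu_nD_n$. So the variance in \eqref{eq:H} is at least $cD_n^2$ for $x$ in a fixed bounded interval. By \eqref{eq:exp} we can choose this interval so that the kernels of the ancestors give it mass at least $1/2$. Hence
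\[
\mathcal C_N(\gb_c)\ge c\sum_{n<N}b^{-n}D_n^2-C .
\]
Finally, \eqref{eq:D} and Lemma~\ref{lem:asym} show that $b^{-n}D_n^2=n^{-2/3+o(1)}$ if $d=4$, and that $b^{-n}D_n^2\ge e^{\gep n/4}$ for $n$ large if $d<4$. Together with \eqref{eq:Cup}, this completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{A} A.~Aharony, \emph{New singularities in the critical behavior of random Ising models at marginal dimensionalities}, Phys. Rev. B \textbf{13} (1976), 2092.
\bibitem{AH} A.~Aharony and A.~B.~Harris, \emph{Absence of self-averaging and universal fluctuations in random systems near critical points}, Phys. Rev. Lett. \textbf{77} (1996), 3700.
\bibitem{AW} M.~Aizenman and J.~Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Commun. Math. Phys. \textbf{130} (1990), 489--528.
\bibitem{B+} H.~G.~Ballesteros et al., \emph{The four dimensional site-diluted Ising model: a finite-size scaling study}, arXiv:hep-lat/9707017.
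\bibitem{BBS} R.~Bauerschmidt, D.~C.~Brydges and G.~Slade, \emph{Introduction to a renormalisation group method}, Lecture Notes in Math. \textbf{2242}, Springer, 2019.
\bibitem{BL} Q.~Berger and H.~Lacoin, \emph{Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift}, J. Inst. Math. Jussieu \textbf{17} (2018), 305--346.
\bibitem{BS} P.~M.~Bleher and Ya.~G.~Sinai, \emph{Critical indices for Dyson's asymptotically-hierarchical models}, Commun. Math. Phys. \textbf{45} (1975).
\bibitem{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras, \emph{Universality in marginally relevant disordered systems}, Ann. Appl. Probab. \textbf{27} (2017), 3050--3112.
\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher and T.~Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. \textbf{57} (1986), 2999.
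\bibitem{CE} P.~Collet and J.-P.~Eckmann, \emph{The $\varepsilon$-expansion for the hierarchical model}, Commun. Math. Phys. \textbf{55} (1977), 67--96.
\bibitem{DS} Y.~Deng and H.~Shen, \emph{The four-dimensional Anderson model: a case study for critical SPDEs}, arXiv:2607.10105.
\bibitem{D} F.~J.~Dyson, \emph{Existence of a phase-transition in a one-dimensional Ising ferromagnet}, Commun. Math. Phys. \textbf{12} (1969), 91--107.
\bibitem{GR} S.~Gabriel and T.~Rosati, \emph{Fluctuations in the weakly coupled 4D Anderson Hamiltonian}, arXiv:2602.22509.
\bibitem{GK} K.~Gaw\c edzki and A.~Kupiainen, \emph{Triviality of $\varphi^4_4$ and all that in a hierarchical model approximation}, J. Stat. Phys. \textbf{29} (1982), 683--698.
\bibitem{GLT1} G.~Giacomin, H.~Lacoin and F.~L.~Toninelli, \emph{Marginal relevance of disorder for pinning models}, Comm. Pure Appl. Math. \textbf{63} (2010), 233--265.
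\bibitem{GLT2} G.~Giacomin, H.~Lacoin and F.~L.~Toninelli, \emph{Disorder relevance at marginality and critical point shift}, arXiv:0906.1942.
\bibitem{GT} G.~Giacomin and F.~L.~Toninelli, \emph{Smoothing effect of quenched disorder on polymer depinning transitions}, Commun. Math. Phys. \textbf{266} (2006), 1--16.
\bibitem{GKR} A.~Gordillo-Guerrero, R.~Kenna and J.~J.~Ruiz-Lorenzo, \emph{The site-diluted Ising model in four dimensions}, arXiv:0908.3964.
\bibitem{GL} G.~Grinstein and A.~Luther, \emph{Application of the renormalization group to phase transitions in disordered systems}, Phys. Rev. B \textbf{13} (1976), 1329.
\bibitem{HHW} T.~Hara, T.~Hattori and H.~Watanabe, \emph{Triviality of hierarchical Ising model in four dimensions}, Commun. Math. Phys. \textbf{220} (2001), 13--40.
\bibitem{H} A.~B.~Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C \textbf{7} (1974), 1671--1692.
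\bibitem{HL} A.~B.~Harris and T.~C.~Lubensky, \emph{Renormalization-group approach to the critical behavior of random-spin models}, Phys. Rev. Lett. \textbf{33} (1974), 1540.
\bibitem{K} D.~E.~Khmelnitskii, \emph{Second-order phase transition in inhomogeneous bodies}, Sov. Phys. JETP \textbf{41} (1975), 981.
\bibitem{Ne} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. \textbf{12} (1973), 211--227.
\bibitem{N} C.~M.~Newman, \emph{Inequalities for Ising models and field theories which obey the Lee--Yang theorem}, Commun. Math. Phys. \textbf{41} (1975), 1--9.
\bibitem{OAI} OpenAI, \emph{Quenched SLE$_3$ universality for the weak random-bond Ising model}, preprint (2026), github.com/openai/math.
\bibitem{S} B.~N.~Shalaev, \emph{Phase transition in a weakly disordered uniaxial ferromagnet}, Sov. Phys. JETP \textbf{46} (1977), 1204.
\end{thebibliography}

\end{document}
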